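\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Entropy solutions of DNLS]{Entropy solutions of the derivative nonlinear Schr\"odinger equation: uniqueness at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

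\begin{abstract}
We consider weak solutions of the derivative nonlinear Schr\"odinger equation (DNLS) on the line with bounded mass and locally integrable nonlinearity. We prove that a single entropy inequality selects exactly one of them for every datum in the critical space $L^2(\R)$. The main step is a rigidity theorem: the entropy production is the curvature of the Lax pair, and it vanishes whenever it is a measure. We also prove that viscous approximations converge strongly in $L^2(\R)$ to the entropy solution, for data of any size. In $H^s(\R)$, $s\ge\frac16$, the entropy condition holds automatically, so that uniqueness is unconditional.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the uniqueness of rough solutions to the Cauchy problem for the derivative nonlinear Schr\"odinger equation
\begin{equation}\label{DNLS}
\begin{cases}
i\dt u+\dx^2u=i\dx(|u|^2u)\\
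u|_{t=0}=u_0\in L^2(\R),
\end{cases}
\qquad (t,x)\in[0,T]\times\R .
\end{equation}
The equation describes long Alfv\'en waves \cite{Mj} and has a Lax pair \cite{KN}. Its scaling $u\mapsto\mu^{1/2}u(\mu^2t,\mu x)$ preserves the $L^2$-norm.

Takaoka \cite{Ta} proved local well-posedness in $H^s(\R)$ for $s\ge\frac12$. After the works \cite{BP,KNV,HKV}, Harrop-Griffiths, Killip, Ntekoume, and Vi\c{s}an reached the critical space. We use their result \cite[Theorem 1.1 and its corollary]{HKNV} in the following form (their equation is \eqref{DNLS} with $x$ replaced by $-x$):
\begin{quote}
\emph{There is a continuous map $(t,u_0)\mapsto\Phi(t)u_0$ from $\R\times L^2(\R)$ to $L^2(\R)$ which gives the global Schwartz solution when $u_0$ is a Schwartz function. For each $s\ge0$ it is also continuous from $\R\times H^s(\R)$ to $H^s(\R)$.}
\end{quote}
Here uniqueness means that all approximations by smooth solutions have the same limit. It does not tell us whether a given function that solves \eqref{DNLS} in the sense of distributions is that limit.

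The latter question, which goes back to Kato \cite{Ka}, has been answered at much higher regularity. Unconditional uniqueness was proved in $H^1(\R)$ by Win \cite{Wi}, in $H^s(\R)$ for $s>\frac12$ by Mosincat and Yoon \cite{MY} (see also \cite{Ki1}), and in $H^{1/2}(\R)$ by Kishimoto \cite{Ki2}. The remaining range, down to the exponent $\frac16$ at which $H^s\subset L^3$, is posed as a problem in \cite{Ki1,Ki2}. Our aim is an intrinsic uniqueness theorem in $L^2(\R)$ itself.

\subsection{Main results}
Let $I=[0,T]$ and $F=|u|^2u$. Besides a bound on the mass, we assume only the integrability that gives a meaning to $F$, and that $F$ vanishes at spatial infinity.

\begin{definition}
A \emph{weak solution} is a function $u\in L^\infty(I;L^2(\R))\cap L^3_{\loc}(I\times\R)$ which solves the equation in the sense of distributions and satisfies
\begin{equation}\label{inf}
\lim_{|y|\to\infty}\int_I\int_y^{y+1}|u|^3\,dx\,dt=0 .
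\end{equation}
\end{definition}

We always take the representative of $u$ that is weakly continuous from $I$ to $L^2(\R)$. This defines $u(0)$.

The local conservation law for the mass has the flux $2\im(\bar uu_x)-\frac32|u|^4$, which is undefined for weak solutions. There is, however, a conservation law with one derivative less. Since \eqref{DNLS} is in divergence form, there is a continuous potential $v$ with
\[
\dx v=u,\qquad \dt v=i\dx u+F ;
\]
see \eqref{pot}. We define the \emph{entropy production} of $u$ as the distribution
\begin{equation}\label{Pi}
\Pi(u):=\dt\im(\bar vu)+\dx\big(2|u|^2-\im(\bar vF)\big)-\dx^2\re(\bar vu)
\end{equation}
on $(0,T)\times\R$. By the equation, it does not change when a constant is added to $v$. It vanishes for smooth solutions. We call $u$ an \emph{entropy solution} if it is a weak solution and $\Pi(u)\le0$.

\begin{theorem}\label{main}
For every $u_0\in L^2(\R)$ and $T>0$, \eqref{DNLS} has exactly one entropy solution, namely $\Phi(t)u_0$. More precisely, the following are equivalent for a weak solution $u$ with $u(0)=u_0$:
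\begin{itemize}
\item[(i)] $\Pi(u)\le0$ or $\Pi(u)\ge0$;
\item[(ii)] $\Pi(u)$ is a locally finite signed measure on $(0,T)\times\R$;
\item[(iii)] $\Pi(u)=0$;
\item[(iv)] $u(t)=\Phi(t)u_0$ for all $t\in I$.
\end{itemize}
\end{theorem}

No smallness, strong continuity in time, or conservation of mass is assumed. The last two properties are consequences of the single inequality $\Pi(u)\le0$.

As in Kruzhkov's theory \cite{Kr}, the entropy solution is the one selected by vanishing viscosity. For $\nu>0$, the DNLS--Burgers equation
\begin{equation}\label{visc}
\dt u=(i+\nu)\dx^2u+\dx(|u|^2u),\qquad u(0)=u_0\in L^2(\R),
\end{equation}
has a unique solution $u_\nu\in C(I;L^2)\cap L^2(I;H^1)$; see Section~\ref{S:visc}.

\begin{theorem}\label{inviscid}
For every $u_0\in L^2(\R)$ and $T>0$, the solutions $u_\nu$ converge in $C(I;L^2(\R))$ to the entropy solution of \eqref{DNLS} as $\nu\downarrow0$.
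\end{theorem}

In the range where the nonlinearity is defined at each fixed time, the entropy condition is automatic.

\begin{corollary}\label{UU}
Every distributional solution $u\in L^\infty(I;H^{1/6}(\R))$ is an entropy solution. Hence DNLS is unconditionally globally well-posed in $H^s(\R)$ for all $s\ge\frac16$.
\end{corollary}

Negative times in Theorem~\ref{main} and Corollary~\ref{UU} follow from the symmetry $u\mapsto\bar u(-t,-x)$.

\subsection{The zero curvature method for weak solutions}
The normal form arguments of \cite{MY,Ki1,Ki2} give Lipschitz estimates for the difference of two solutions. Such estimates are false below $H^{1/2}$ (see the discussion in \cite{HKNV}). We never estimate a difference. Instead we use the Lax pair $\psi_x=U\psi$, $\psi_t=V\psi$, which depends on a spectral parameter $k=\lambda^2$.

For a smooth function, DNLS is equivalent to the vanishing of the curvature $U_t-V_x+[U,V]$. For a weak solution this equivalence is not available, since $[U,V]$ contains the undefined product of $u$ with $\dt v$. The proof of Theorem~\ref{main} has three steps.

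First, we show that if $\Pi(u)$ is a measure, then the curvature exists and equals
\begin{equation}\label{heur}
ik\,\Pi(u)\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation}
This rests on a commutator estimate which closes, with no room to spare, in $L^\infty_tL^2_x\cap L^3_{t,x}$.

Second, we let $k\to i\infty$ in the resulting evolution equation for the transfer matrix. The contribution of \eqref{heur} is of order $k$, while all other terms together are $o(k)$. Hence $\Pi(u)=0$.

Third, a solution with zero curvature has a fundamental matrix $\Psi(t,x;\lambda)$ which is entire and of finite order in $\lambda$. For two solutions with the same datum, $\Psi_1\Psi_2^{-1}$ can be written in terms of Jost functions, and is therefore bounded on every ray other than the coordinate half-axes. By the Phragm\'en--Lindel\"of principle it is constant, and the two solutions agree.

\subsection{Comments and remarks}
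The density $\im(\bar vu)$ is neither convex nor positive. We use the word entropy because of the role it plays. In geometric terms, $\Pi(u)-\dx|u|^2$ is twice the distributional Jacobian of the map $v:(0,T)\times\R\to\C$. For Burgers' equation, one entropy inequality suffices for uniqueness by the theorems of Panov \cite{Pa} and De Lellis, Otto, and Westdickenberg \cite{DOW}, but there the entropy production is in general a nonzero measure. For DNLS it is either zero or not a measure.

The closest results for other equations concern KdV and mKdV. Chapouto, Killip, and Vi\c{s}an \cite{CKV} proved uniqueness of bounded solutions of KdV by deriving the evolution of the diagonal Green's function from the equation. Ouyang \cite{Ou} proved uniqueness of Green solutions of KdV in $H^{-1}$ and of defocusing mKdV in $L^2$. Green solutions, introduced in \cite{KMV}, are defined by a family of nonlocal identities, one for each large spectral parameter. Here such a family is deduced from one local inequality.

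Several of our tools have well-known models. The commutators in Section~\ref{S:rough} are those used for the Euler equations in \cite{CET,DR}. The argument with entire functions is modelled on Bennewitz's proof \cite{Be} of the Borg--Marchenko theorem. The estimate in Section~\ref{S:visc} is a viscous version of the local smoothing that \cite{HKNV} obtains from the microscopic conservation laws of \cite{TX}. The proof of Corollary~\ref{UU} uses Strichartz estimates on frequency-dependent time intervals, as in \cite{KT,Ki2}. The passage from uniqueness to the inviscid limit follows the strategy of Molinet \cite{Mo} for the Benjamin--Ono equation. For earlier inviscid limits of derivative Ginzburg--Landau equations, with small and more regular data, see \cite{HWG}.

We do not decide here whether the entropy condition can be dropped below $H^{1/6}$, and we do not treat the torus. The uniqueness part of Theorem~\ref{main} does not use \cite{HKNV}; the existence part and Theorem~\ref{inviscid} do.

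\subsection{Organization of the paper}
Section~\ref{S:lax} collects identities for regular solutions and estimates for the spectral problem. Section~\ref{S:rough} extends the identities to weak solutions and proves the rigidity of $\Pi(u)$. Section~\ref{S:uniq} proves uniqueness when $\Pi(u)=0$, and Section~\ref{S:visc} contains the estimates for \eqref{visc}. The main results are deduced in Section~\ref{S:proofs}.

\subsection{Notation}
Throughout, $M$ is an upper bound for $\sup_t\|u(t)\|_{L^2}^2$. We write $\sigma=\operatorname{diag}(1,-1)$, and $\mathbf e_1,\mathbf e_2$ for the standard basis of $\C^2$. Always $k=\lambda^2$. We fix an even $\varphi\in C_c^\infty(-1,1)$ with $\varphi\ge0$ and $\int\varphi=1$, and set $f^\eps=\varphi_\eps*f$, where $\varphi_\eps=\eps^{-1}\varphi(\cdot/\eps)$. Convolutions are in $x$ only. For $\im k>0$ we put $\gamma_k(x)=e^{2ikx}\mathbf 1_{x>0}$.

\section{The zero curvature equation}\label{S:lax}

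\subsection{Identities for the forced equation}
Consider
\begin{equation}\label{forced}
\dt u=\dx(i\dx u+H),\qquad H=|u|^2u+R .
\end{equation}
Fix $\chi\in C_c^\infty(\R)$ with $\int\chi=1$. The function
\begin{equation}\label{pot}
v(t,x)=\int\chi(y)\int_y^xu(t,z)\,dz\,dy+\int_0^t\!\!\int(H\chi-iu\chi')\,dy\,dt'
\end{equation}
satisfies $v_x=u$ and $v_t=iu_x+H$. For a weak solution ($R=0$) it is continuous.

In this subsection $u$ and $H$ are smooth in $x$, the $x$-derivatives of $u$ are absolutely continuous in $t$, and those of $H$ are integrable in $t$, locally uniformly in $x$. We have
\[
\dt\im(\bar vu)-\dx\im(\bar vv_t)=2\im(\bar v_tu)=-\dx|u|^2+2\im(\bar Ru)
\]
and $\im(\bar vv_t)=\dx\re(\bar vu)-|u|^2+\im(\bar vH)$. Therefore
\begin{equation}\label{balance}
\dt\im(\bar vu)+\dx\big(2|u|^2-\im(\bar vH)\big)-\dx^2\re(\bar vu)=2\im(\bar Ru).
\end{equation}

Set
\[
Q=\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix},\qquad
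Z=\begin{pmatrix}0&iu_x+H\\ -i\bar u_x+\bar H&0\end{pmatrix},
\]
so that $Q_t=Z_x$. The Kaup--Newell pair is
\[
U=-ik\sigma+\lambda Q,\qquad V=-i(2k^2+k|u|^2)\sigma+2\lambda^3Q+\lambda Z .
\]
If $R=0$, then $Z=i\sigma Q_x+|u|^2Q$ and $[U,V]=2\lambda^3Q_x-ik\,\dx|u|^2\sigma=V_x-\lambda Z_x$. Adding the contribution of $R$ to the commutator, we find
\begin{equation}\label{curv}
\cF:=U_t-V_x+[U,V]=2ik\im(\bar Ru)\,\sigma-2i\lambda^3\begin{pmatrix}0&R\\-\bar R&0\end{pmatrix}.
\end{equation}

The transfer matrix $E(x,y)=E(t;x,y;\lambda)$ is defined by $\dx E=U(x)E$ and $E(y,y)=1$. It has determinant one and satisfies $\partial_yE=-EU(y)$. The matrix $D=\dt E-V(x)E+EV(y)$ vanishes at $x=y$ and solves $D_x=UD+\cF E$. Hence
\begin{equation}\label{Et}
\dt E=V(x)E-EV(y)+\int_y^xE(x,z)\cF(z)E(z,y)\,dz .
\end{equation}

\subsection{The spectral problem with an $L^2$ potential}
The transfer matrix is defined for any $u\in L^2(\R)$. For $\im k>0$ and $y\le x$ write
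\[
\cN(x,y)=e^{ik(x-y)}E(x,y)=\begin{pmatrix}a&c\\b&d\end{pmatrix}.
\]
The first column and the first row satisfy
\begin{equation}\label{abc}
a_x=\lambda ub,\quad b_x=2ikb+\lambda\bar ua;\qquad
a_y=-\lambda\bar uc,\quad c_y=-2ikc-\lambda ua ,
\end{equation}
where $u$ is evaluated at the variable of differentiation.

\begin{lemma}\label{L:jost}
Let $\|u\|_{L^2}^2\le M$, and let $\lambda\ne0$ lie on a fixed ray on which $\im k>0$.

\textup{(i)} The quantities $|\cN(x,y)|$, $\|\lambda b(\cdot,y)\|_{L^2(y,\infty)}$ and $\|\lambda c(x,\cdot)\|_{L^2(-\infty,x)}$ are bounded by a constant depending only on $M$ and the ray.

\textup{(ii)} As $\lambda\to\infty$, we have $b(x,y)\to0$, $c(x,y)\to0$,
\[
a(x,y)\to a_\infty(x,y):=\exp\Big(\frac i2\int_y^x|u|^2\Big),
\]
and
\[
\big\|\lambda b(\cdot,y)-\tfrac i2\bar ua(\cdot,y)\big\|_{L^2(y,\infty)}+\big\|\lambda c(x,\cdot)-\tfrac i2ua(x,\cdot)\big\|_{L^2(-\infty,x)}\to0 .
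\]

\textup{(iii)} The pair $(a,b)$ has a limit as $y\to-\infty$, and $(a,c)$ has a limit as $x\to\infty$, locally uniformly in the other variable. The limits also satisfy \textup{(i)} and \textup{(ii)}.
\end{lemma}

\begin{proof}
The two systems in \eqref{abc} are exchanged by $u\mapsto\bar u(-\,\cdot)$, so we discuss the columns. Replacing $u$ by $u\mathbf 1_{(y,\infty)}$, we have
\begin{equation}\label{volt}
b=\lambda\,\gamma_k*(\bar ua),\qquad a(x)=1+\lambda\int_{-\infty}^xub .
\end{equation}
This is a Volterra equation for $a$. Its kernel is bounded by
\[
\varpi(z)=|k||u(z)|\int_z^\infty|\gamma_k(z'-z)||u(z')|\,dz',\qquad \|\varpi\|_{L^1}\le\frac{|k|M}{2\im k}.
\]
So $a$ is bounded. Since $|\lambda|\|\gamma_k\|_{L^2}+|k|\|\gamma_k\|_{L^1}\lesssim1$, the bounds on $b$ follow. The entry $c$ solves the same Volterra equation with the bounded source $\lambda\int_y^xu(z)\gamma_k(z-y)\,dz$ in place of $1$, and $d=\gamma_k(\cdot-y)+\lambda\gamma_k*(\bar uc)$. This proves (i). The Volterra series converges uniformly on bounded subsets of $L^2$, and each term is continuous in $u\in L^2$. This gives the limits in (iii), which again solve \eqref{volt}.

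For (ii), note that $\|\lambda|\gamma_k|*|u|\|_{L^\infty}\to0$. This is clear for bounded $u$ and follows in general by density. Thus $b\to0$. Next, $|a(x)-a(x')|\lesssim\|u\|_{L^2(x,x')}$ by (i), so the functions $\bar ua$ form a precompact subset of $L^2$ as $\lambda$ varies. The kernels $k\gamma_k$ are bounded in $L^1$, concentrate at the origin, and have integral $i/2$. Hence $\lambda b-\frac i2\bar ua\to0$ in $L^2$. Then \eqref{volt} gives $a=1+\frac i2\int_{-\infty}^x|u|^2a+o(1)$ uniformly, and Gronwall's inequality shows that $a\to a_\infty$.
\end{proof}

\section{Justification of the zero curvature equation for rough solutions}\label{S:rough}

Let $u$ be a weak solution, and define $U$, $V$ with $H=F$. For fixed $\lambda$, the matrix $E$ is locally bounded in $H^1$ as a function of $x$ or of $y$, uniformly in $t$. It is continuous in $(t,x,y)$. Indeed, if $t_n\to t$, then a subsequence of $E(t_n)$ converges locally uniformly, and the weak convergence $u(t_n)\rightharpoonup u(t)$ allows us to pass to the limit in the integral equation.

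If $\psi$ is locally bounded and $\psi_x=U\psi$, we define the products with $u_x$ that occur in $V\psi$ by
\begin{equation}\label{prod}
u_x\psi:=\dx(u\psi)-uU\psi ,
\end{equation}
and similarly for $\bar u_x$ and for $EV(y)$. Thus, for $\alpha\in C_c^\infty(\R)$, the function $\int\alpha V\psi\,dx$ belongs to $L^1(I)$.

\subsection{The curvature of a weak solution}

\begin{proposition}\label{P:curv}
Suppose that $\Pi=\Pi(u)$ is a locally finite measure on an open rectangle $J\times J'\subset(0,T)\times\R$. Then for each $\lambda\in\C$,
\begin{equation}\label{Etweak}
\dt E=V(x)E-EV(y)+ik\int_y^xE(x,z)\sigma E(z,y)\,\Pi(t,dz)
\end{equation}
in $\mathcal D'(J\times J'\times J')$. The last term acts on a test function $\phi$ as $ik\int g\,d\Pi$, where
\begin{equation}\label{g}
g(t,z)=\iint\phi(t,x,y)\big(\mathbf 1_{y<z}-\mathbf 1_{x<z}\big)E(x,z)\sigma E(z,y)\,dx\,dy .
\end{equation}
\end{proposition}

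\begin{proof}
Choose compact intervals $K\Subset K'\subset J'$ such that $\phi$ is supported in $J\times K\times K$, and let $\eps$ be small. Constants may depend on $\lambda$, $\phi$ and $M$. Put
\[
h(t)=1+\|u(t)\|_{L^3(K')}^3,\qquad \omega_\eps(t)=\sup_x\|u(t)\|_{L^2(x-\eps,x+\eps)} .
\]
Then $h\in L^1(I)$, while $\omega_\eps$ is bounded and tends to zero for each $t$. Also $\|u^\eps\|_{L^\infty_x}\lesssim\eps^{-1/2}\omega_\eps$.

\smallskip
\noindent\textbf{Step 1: Mollification.}
The function $u^\eps$ solves \eqref{forced} with $H=F^\eps$ and $R_\eps=F^\eps-|u^\eps|^2u^\eps$, and $R_\eps\to0$ in $L^1_{\loc}$. Let $V_\eps,\cF_\eps,E_\eps,g_\eps$ be the objects built from $u^\eps$, and let $\Pi_\eps=2\im(\bar R_\eps u^\eps)$. The $E_\eps$ are bounded on $I\times K\times K$, and for each $t$ they converge to $E$ uniformly on $K\times K$.

Test \eqref{Et} for $u^\eps$ against $\phi$. By \eqref{prod} and the convergence $u^\eps\to u$ in $L^3_{\loc}$, the first three terms converge to those of \eqref{Etweak}. The off-diagonal part of \eqref{curv} contributes $o(1)$. The diagonal part contributes $ik\iint\Pi_\eps g_\eps$. For each $t$ we have $g_\eps\to g$ uniformly in $z$, and $g$ is continuous. So by bounded convergence
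\[
\int g_\eps\,d\Pi^\eps=\int(g_\eps)^\eps\,d\Pi\to\int g\,d\Pi ,
\]
where $\Pi^\eps=\varphi_\eps*\Pi$. It remains to prove that
\begin{equation}\label{goal}
\langle\Pi^\eps-\Pi_\eps,g_\eps\rangle\to0 .
\end{equation}

\smallskip
\noindent\textbf{Step 2: Derivatives of $g_\eps$.}
We claim that
\begin{equation}\label{gbounds}
|\partial_zg_\eps|\lesssim1+|u^\eps|,\qquad
|\partial_z^2g_\eps|+|\dt g_\eps|\lesssim|\partial_zu^\eps|+|u^\eps|^2+|F^\eps|+\eps^{-1}h(t).
\end{equation}
A $z$-derivative in \eqref{g} either replaces $\sigma$ by $[\sigma,U(z)]$, or falls on the indicator functions and produces
\[
\int\phi(t,x,z)E(x,z)\sigma\,dx-\int\phi(t,z,y)\sigma E(z,y)\,dy .
\]
This gives the bounds for the $z$-derivatives. For the time derivative, observe that
\[
\int_K\big(|V_\eps|+|\cF_\eps|\big)\,dx\lesssim\eps^{-1}+\eps^{-1/2}h\lesssim\eps^{-1}h .
\]
By \eqref{Et}, $|\dt E_\eps(x,z)|\lesssim|V_\eps(x)|+|V_\eps(z)|+\eps^{-1}h$, and likewise for $E_\eps(z,y)$. Integrating in $x$ and $y$ proves \eqref{gbounds}.

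\smallskip
\noindent\textbf{Step 3: The commutators.}
Set
\[
p=(\bar vu)^\eps-\bar v^\eps u^\eps,\qquad q=(|u|^2)^\eps-|u^\eps|^2,\qquad r=(\bar vF)^\eps-\bar v^\eps F^\eps .
\]
We compare the mollification of \eqref{Pi} with \eqref{balance} for $u^\eps$, whose potential is $v^\eps$. This gives
\begin{equation}\label{comm}
\langle\Pi^\eps-\Pi_\eps,g_\eps\rangle=-\iint\Big(\im p\;\dt g_\eps+\re p\;\partial_z^2g_\eps+(2q-\im r)\,\partial_zg_\eps\Big)dz\,dt .
\end{equation}
For fixed $\eps$, the function $g_\eps$ is continuous, its $z$-derivatives are bounded, and $\dt g_\eps$ is integrable. So it is an admissible test function, by approximation.

Let $\mu(z)=\int_{z-\eps}^{z+\eps}|u|$. Then $|v(z-y)-v^\eps(z)|\le\mu(z)\lesssim\eps^{1/2}\omega_\eps$ for $|y|\le\eps$, and $\|\mu\|_{L^\ell(K)}\le2\eps\|u\|_{L^\ell(K')}$ for $\ell=2,3$. We have
\[
p(z)=\int\varphi_\eps(y)\big(\bar v(z-y)-\bar v^\eps(z)\big)u(z-y)\,dy ,
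\]
and there is the same formula for $r$ with $F$ in place of $u$. It follows that
\[
\|p\|_{L^\infty}\lesssim\omega_\eps^2,\qquad \|r\|_{L^1(K)}\lesssim\eps^{1/2}\omega_\eps h .
\]
In the formula for $p$ we may replace $u(z-y)$ by $u(z-y)-u(z)$. Hence
\[
\|p\|_{L^{\ell/2}(K)}\lesssim\eps\|u\|_{L^\ell(K')}\sup_{|y|\le\eps}\|u(\cdot-y)-u\|_{L^\ell(K)},\qquad\ell=2,3 .
\]
By \eqref{gbounds}, the $z$-integral in \eqref{comm} is bounded by a constant times
\[
\|p\|_{L^{3/2}}\,\eps^{-1}\|u\|_{L^3(K')}+\|p\|_{L^\infty}h+\|p\|_{L^1}\,\eps^{-1}h
+\|q\|_{L^{3/2}}\big(1+\|u\|_{L^3(K')}\big)+\|r\|_{L^1}\,\eps^{-1/2},
\]
with the norms of $p,q,r$ taken over $K$. Each of the five terms is $O(h(t))$ and tends to zero whenever $h(t)<\infty$. Dominated convergence gives \eqref{goal}.
\end{proof}

\subsection{Rigidity of the entropy production}

\begin{proposition}\label{P:rigid}
If $\Pi(u)$ is a locally finite measure on an open set $\Omega\subset(0,T)\times\R$, then $\Pi(u)=0$ in $\Omega$.
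\end{proposition}

\begin{proof}
We may assume that $\Omega=J\times J'$. We work in the region $y<x$ and take $k=i\kappa$ with $\kappa>0$. Multiply the $(1,1)$ entry of \eqref{Etweak} by $e^{ik(x-y)}$. The two terms containing $k^2$ cancel. By \eqref{abc},
\[
u_xb=(ub)_x-2ikub-\lambda|u|^2a,\qquad \bar u_yc=(\bar uc)_y+2ik\bar uc+\lambda|u|^2a .
\]
After division by $k$ we obtain
\begin{align*}
-i\int_y^x&\big(a(x,z)a(z,y)-c(x,z)b(z,y)\big)\,\Pi(t,dz)\\
&=-k^{-1}\dt a+\Big[4u\big(\lambda b-\tfrac i2\bar ua\big)+\lambda^{-1}\big(i(ub)_x+Fb\big)\Big]_{u=u(t,x)}\\
&\qquad\qquad\ \ -\Big[4\bar u\big(\lambda c-\tfrac i2ua\big)+\lambda^{-1}\big(-i(\bar uc)_y+\bar Fc\big)\Big]_{u=u(t,y)} .
\end{align*}
Let $\kappa\to\infty$. Lemma~\ref{L:jost} applies at every time $t$, with bounds that are uniform in $t$. By dominated convergence, the right-hand side tends to zero in the sense of distributions. The integrand on the left is bounded and tends to $a_\infty(t;x,y)$ at every point with $y<z<x$.

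Define a locally finite measure $\mathfrak m$ on $\{(t,x,y)\in J\times J'\times J':y<x\}$ by
\[
\int\phi\,d\mathfrak m=\int\Big(\iint_{y<z<x}\phi(t,x,y)\,dx\,dy\Big)\,d\Pi(t,z).
\]
We have shown that $a_\infty\mathfrak m=0$. Since $a_\infty$ is a Borel function of modulus one, $\mathfrak m=0$. Replacing $\phi$ by $\dx\phi$ gives
\[
\int\Big(\int\phi(t,z,y)\,dy\Big)\,d\Pi(t,z)=0 .
\]
Every test function on $\Omega$ has the form $\int\phi(t,z,y)\,dy$ with $\phi$ supported in $y<z$. So $\Pi=0$ in $\Omega$.
\end{proof}

\section{Uniqueness of solutions with zero curvature}\label{S:uniq}

In this section $u$ is a weak solution with $\Pi(u)=0$. By Proposition~\ref{P:curv},
\begin{equation}\label{flat}
\dt E=V(x)E-EV(y)\qquad\text{in }\mathcal D'((0,T)\times\R^2).
\end{equation}
Since $E$ is continuous, its averages against test functions of $(x,y)$ are absolutely continuous on the closed interval $I$.

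By a \emph{Lax solution} we mean a continuous vector or matrix function $\psi$ on $I\times\R$ such that $\psi_x=U\psi$ for each $t$, and $\psi_t=V\psi$ in the sense of distributions.

\begin{lemma}\label{L:Psi}
For each $\lambda\in\C$ there is an invertible matrix Lax solution $\Psi$ with $\Psi(0,0)=1$, and every Lax solution $\psi$ equals $\Psi\psi(0,0)$. For fixed $(t,x)$, the matrices $\Psi^{\pm1}$ are entire functions of $\lambda$ of order at most $4$. Moreover,
\begin{equation}\label{sym}
\Psi|_{\lambda=0}=1,\qquad \Psi(\bar\lambda)=\sigma_1\overline{\Psi(\lambda)}\sigma_1,\quad\text{where }\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $V$ cannot be evaluated at a point, so we average it. Let $\rho\ge1$ and $|\lambda|\le\rho$. Since $\int_0^\ell|U|\le\rho^2\ell+\rho(\ell M)^{1/2}$, we can choose $\ell\le1$ with $\ell\sim_M\rho^{-2}$ such that $|E(x,y)-1|\le\frac12$ for $x,y\in[0,\ell]$. Take $\beta\in C_c^\infty(0,\ell)$ with $\beta\ge0$, $\int\beta=1$, $|\beta|\lesssim\ell^{-1}$ and $|\beta'|\lesssim\ell^{-2}$. Set
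\[
G(t,x)=\int E(x,y)\beta(y)\,dy=E(x,0)G(t,0),\qquad
\Lambda(t)=G(t,0)^{-1}\int E(0,y)V(y)\beta(y)\,dy .
\]
Here $|G(t,0)-1|\le\frac12$, so the inverse exists. By \eqref{prod} and the Cauchy--Schwarz inequality,
\[
|\Lambda(t)|\lesssim_M\rho^4\big(1+\|u(t)\|_{L^3(0,1)}^3\big)\in L^1(I).
\]
Equation \eqref{flat} gives $G_t=VG-G\Lambda$. Let $S$ solve $S'=\Lambda S$ with $S(0)=G(0,0)^{-1}$. Then $\Psi=GS$ is an invertible Lax solution with $\Psi(0,0)=1$. For fixed $(t,x)$ it is holomorphic in $|\lambda|<\rho$, and $|\Psi^{\pm1}|\le\exp(C\rho^4)$ with $C$ independent of $\rho$.

Any Lax solution can be written as $\psi=\Psi\xi(t)$. Both $\int\beta\psi\,dx$ and $\int\beta\Psi\,dx$ are absolutely continuous in $t$, and the latter is invertible. So $\xi$ is absolutely continuous. The time equation then gives $\Psi\xi'=0$, so $\xi$ is constant. In particular $\Psi$ does not depend on $\rho$, and it is entire. Finally, $U$ and $V$ vanish at $\lambda=0$ and have the symmetry in \eqref{sym}, so \eqref{sym} follows by uniqueness.
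\end{proof}

For $\im k>0$, Lemma~\ref{L:jost} defines at each time the Jost functions
\begin{align*}
\psi^-(x)&=\lim_{y\to-\infty}e^{-iky}E(x,y)\mathbf e_1=e^{-ikx}\begin{pmatrix}a(x,-\infty)\\ b(x,-\infty)\end{pmatrix},\\
\psi^+(x)&=\lim_{y\to+\infty}e^{iky}E(x,y)\mathbf e_2=e^{ikx}\begin{pmatrix}-c(\infty,x)\\ a(\infty,x)\end{pmatrix}.
\end{align*}
The next lemma is the only place where \eqref{inf} is used.

\begin{lemma}\label{L:evol}
For $\im k>0$, the functions $e^{\pm2ik^2t}\psi^\pm$ are Lax solutions.
\end{lemma}

\begin{proof}
Let $\beta\in C_c^\infty(0,1)$ with $\int\beta=1$, and put
\[
\psi_Y(t,x)=\int e^{-iky}E(x,y)\mathbf e_1\,\beta(y-Y)\,dy .
\]
For $x$ in a compact set and $Y$ near $-\infty$, \eqref{flat} gives
\[
\dt\psi_Y=(V+2ik^2)\psi_Y-e^{-ikx}\int\cN(x,y)\big(V(y)+2ik^2\sigma\big)\mathbf e_1\,\beta(y-Y)\,dy .
\]
We have $|\cN|\lesssim1$ and $|\partial_y\cN|\lesssim1+|u(y)|$. After integrating the term with $\bar u_y$ by parts, we see that the last integral is $O\big(\int_Y^{Y+1}(|u|+|u|^3)\,dy\big)$. By \eqref{inf}, it tends to zero in $L^1(I)$ as $Y\to-\infty$.

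Also $\psi_Y\to\psi^-$ for every $t$, boundedly and locally uniformly in $x$. Hence, for all $\alpha\in C_c^\infty(\R)$ and all $t\in I$,
\[
\int\alpha\big(\psi^-(t)-\psi^-(0)\big)\,dx=\int_0^t\!\!\int\alpha\,(V+2ik^2)\psi^-\,dx\,dt' .
\]
The functions $\psi^-(t,\cdot)$ are locally equicontinuous, so this identity also shows that $\psi^-$ is continuous. The proof for $\psi^+$ is the same. There we let $Y\to+\infty$ and use that $e^{ik(y-x)}E(x,y)$ is the adjugate of $\cN(y,x)$ for $y\ge x$.
\end{proof}

\begin{proposition}\label{P:uniq}
Let $u_1,u_2$ be weak solutions with $\Pi(u_1)=\Pi(u_2)=0$ and $u_1(0)=u_2(0)$. Then $u_1=u_2$.
\end{proposition}

\begin{proof}
For $\im k>0$ and $j=1,2$, let $W_j=(\psi_j^-,\psi_j^+)\,e^{ikx\sigma}$. By Lemma~\ref{L:jost}, for each fixed $(t,x)$ and along each ray on which $\im k>0$, the matrix $W_j(t,x)$ tends to a diagonal unitary matrix as $\lambda\to\infty$. By Lemmas~\ref{L:Psi} and \ref{L:evol},
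\[
\Psi_j(t,x)\,W_j(0,0)=W_j(t,x)\,e^{-i(kx+2k^2t)\sigma}.
\]
Since the initial data agree, $W_1(0,0)=W_2(0,0)$. Thus, for large $\lambda$ on such a ray,
\[
\Theta(\lambda):=\Psi_1(t,x)\Psi_2(t,x)^{-1}=W_1(t,x)W_2(t,x)^{-1}.
\]
So $\Theta$ is bounded on this ray. By \eqref{sym}, it is bounded on every ray except possibly the four coordinate half-axes.

Now $\Theta$ is entire of order at most $4$. Finitely many of the good rays divide the plane into sectors of opening less than $\pi/4$. By the Phragm\'en--Lindel\"of principle $\Theta$ is bounded, and so $\Theta\equiv\Theta(0)=1$. Therefore $\Psi_1=\Psi_2$ on $I\times\R$. As $U_j=(\dx\Psi_j)\Psi_j^{-1}$, we conclude that $u_1=u_2$.
\end{proof}

\section{The estimates uniform in the viscosity}\label{S:visc}

For $\nu>0$, equation \eqref{visc} has the energy identity
\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2+2\nu\int_0^t\|u_x\|_{L^2}^2\,dt'=\|u_0\|_{L^2}^2 ,
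\end{equation}
which controls $u$ in $L^4_tL^\infty_x$. Also $\|F\|_{H^n}\lesssim\|u\|_{L^\infty}^2\|u\|_{H^n}$, and $\|F(u)-F(\tilde u)\|_{L^2}\lesssim(\|u\|_{L^\infty}^2+\|\tilde u\|_{L^\infty}^2)\|u-\tilde u\|_{L^2}$. The energy method, exactly as for the two-dimensional Navier--Stokes equations, therefore gives a unique global solution in $C_tL^2\cap L^2_tH^1$. It is smooth with values in $H^\infty$ for $t>0$. We also allow $\nu=0$ below, in which case $u$ is a Schwartz solution of \eqref{DNLS}.

\begin{proposition}\label{P:apriori}
For each $M$ there is $\delta>0$ with the following property. Let $\cK\subset L^2(\R)$ be compact, $0\le\nu\le1$ and $T'\le T$. Let $u$ solve \eqref{visc} with $\|u(0)\|_{L^2}^2\le M$, and suppose that $\operatorname{dist}_{L^2}(u(t),\cK)\le\delta/2$ for $0\le t\le T'$. Then for all $x_0\in\R$ and $0<|y|\le1$,
\begin{equation}\label{apriori}
\int_0^{T'}\!\!\int_{x_0}^{x_0+1}\Big(|u|^{16/5}+|y|^{-6/13}|u(t,x+y)-u(t,x)|^2\Big)\,dx\,dt\le C(M,T,\cK).
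\end{equation}
\end{proposition}

\begin{proof}
We take $k=i\kappa$ and introduce the averages $A_\kappa f=2\kappa\,\gamma_k*f$. Then $\|A_\kappa|f|\|_{L^\infty}\le\kappa^{1/2}\|f\|_{L^2}$, and $\kappa^{-1/2}\|A_\kappa|f|\|_{L^\infty}\to0$ uniformly for $f\in\cK$. So there is $\kappa_0\ge1$ such that
\begin{equation}\label{small}
A_\kappa|u|\le\delta\kappa^{1/2}\qquad\text{on }[0,T']\times\R,\quad\text{for }\kappa\ge\kappa_0 .
\end{equation}
Let $\delta\le\frac12$ and $\kappa\ge\kappa_0$. In Steps 1 and 2, implicit constants depend only on $M$ and $T$. The function $u$ solves \eqref{forced} with $R=\nu u_x$, and $\|R\|_{L^2_{t,x}}\lesssim\nu^{1/2}$ by \eqref{energy}.

\smallskip
\noindent\textbf{Step 1: A local balance law.}
By \eqref{small}, the equation $m=\frac{\lambda}{2\kappa}A_\kappa(\bar u-um^2)$ can be solved by contraction in the ball $\|m\|_{L^\infty}\le\delta$. The solution satisfies
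\begin{equation}\label{ric}
m_x=-2\kappa m+\lambda\bar u-\lambda um^2,\qquad |m|\le\kappa^{-1/2}A_\kappa|u|\le\delta,\qquad\|m\|_{L^2}\lesssim\kappa^{-1/2}.
\end{equation}
For $t>0$, the function $n=m_t-(V_{21}-2V_{11}m-V_{12}m^2)$ belongs to $L^2(\R)$. The Riccati equation in \eqref{ric} reads $m_x=U_{21}-2U_{11}m-U_{12}m^2$. Using it and the definition of $\cF$, we compute
\begin{gather}
n_x=-(2\kappa+2\lambda um)n+\cF_{21}-2\cF_{11}m-\cF_{12}m^2,\label{neq}\\
\dt(\lambda um)-\dx(V_{11}+V_{12}m)=\cF_{11}+\cF_{12}m+\lambda un .\label{micro}
\end{gather}
Invert $\dx+2\kappa$ in \eqref{neq} by convolution with $\gamma_k$. Young's inequality and \eqref{curv} give
\[
\|n\|_{L^2}\lesssim\delta\|n\|_{L^2}+\kappa^{1/2}\|R\|_{L^2}.
\]
For small $\delta$, it follows that the right-hand side of \eqref{micro} is $O(\kappa\|R\|_{L^2})$ in $L^1_x$.

Put $p=m_x/\lambda$. By \eqref{ric}, $-ik|u|^2+2\lambda^3um=-ik(up+u^2m^2)$. Multiplying \eqref{micro} by $i/k$, we obtain
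\begin{equation}\label{law}
\big\|\dt(ium/\lambda)-\dx j\big\|_{L^1_x}\lesssim\|R\|_{L^2},\qquad
j=2up-\frac{(um)_x}\lambda+u^2m^2+\frac{i(F+R)m}\lambda .
\end{equation}

\smallskip
\noindent\textbf{Step 2: Coercivity of the flux.}
By \eqref{ric}, $u=\bar p+2\kappa\bar m/\bar\lambda+\bar u\bar m^2$. Thus $\re(up)=|p|^2+\dx|m|^2+\re(\bar u\bar m^2p)$, and
\[
\re j\ge|p|^2+\dx\big(2|m|^2-\re(um/\lambda)\big)-2|u|^2|m|^2-\kappa^{-1/2}\big(|u|^3+|R|\big)|m| .
\]
Test \eqref{law} against $\arctan(x-x_0)$ on $[0,T']\times\R$, and write $w=(1+(x-x_0)^2)^{-1}$. Since $\|um/\lambda\|_{L^1}+\|m\|_{L^2}^2\lesssim\kappa^{-1}$, we get
\[
\iint w|p|^2\lesssim\kappa^{-1}+\nu^{1/2}+B(\kappa),\qquad B(\kappa):=\iint w\big(|u|^2|m|^2+\kappa^{-1/2}|u|^3|m|\big).
\]
Now $p=(1-A_\kappa)(\bar u-um^2)$, and $A_\kappa$ is bounded on $L^2(w\,dx)$ uniformly in $\kappa\ge1$ and $x_0$. Hence the same bound holds for
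\[
D(\kappa):=\iint w\,|u-A_\kappa u|^2 .
\]
If $\nu^{1/2}>\kappa^{-2/3}$, we use instead $D(\kappa)\lesssim\kappa^{-2}\|u_x\|_{L^2_{t,x}}^2\lesssim\kappa^{-2}\nu^{-1}$. In both cases
\begin{equation}\label{D}
D(\kappa)\le C(M,T)\,\kappa^{-2/3}+C_0B(\kappa),
\end{equation}
where $C_0$ is an absolute constant. The smallness of $\delta$ required so far depends only on $M$.

\smallskip
\noindent\textbf{Step 3: Integration in $\kappa$.}
Let $X=\iint w|u|^{16/5}$, which is finite because $u\in L^2_{t,x}\cap L^6_{t,x}$. Let $u^*=\sup_{\kappa\ge1}A_\kappa|u|$, so that $u^*\ge|u|$. This function is dominated by the maximal function of $u$ over intervals of length at most $2$, plus $e^{-|\cdot|}*|u|$. Since $w(x)\le2(1+(x-x')^2)w(x')$, the maximal theorem gives $\iint w(u^*)^{16/5}\lesssim X$ with an absolute constant.

By \eqref{ric}, $|m|\le\min(\delta,\kappa^{-1/2}u^*)$. Splitting the integrals at $\kappa=(u^*/\delta)^2$, we find
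\[
\int_{\kappa_0}^\infty\kappa^{-2/5}|m|^2\,d\kappa\lesssim\delta^{4/5}(u^*)^{6/5},\qquad
\int_{\kappa_0}^\infty\kappa^{-9/10}|m|\,d\kappa\lesssim\delta^{4/5}(u^*)^{1/5}.
\]
So \eqref{D} yields, with an absolute constant $C_1$,
\begin{equation}\label{up}
\int_{\kappa_0}^\infty\kappa^{-2/5}D(\kappa)\,d\kappa\le C(M,T)+C_1\delta^{4/5}X .
\end{equation}
On the other hand, \eqref{small} shows that $|u|\le2|u-A_\kappa u|$ wherever $|u|^2>\kappa\ge\kappa_0$. Therefore
\[
\int_{\kappa_0}^\infty\kappa^{-2/5}D(\kappa)\,d\kappa\ge\frac14\iint w|u|^2\cdot\frac53\big(|u|^{6/5}-\kappa_0^{3/5}\big)\ge\frac5{12}\big(X-\kappa_0^{3/5}MT\big).
\]
For small $\delta$, we conclude that $X$ and the left-hand side of \eqref{up} are at most $C(M,T,\cK)$.

In particular, for each $L\ge\kappa_0$ there is $\kappa\in[L,2L]$ with $D(\kappa)\lesssim L^{-3/5}$. Since $\|\dx A_\kappa u\|_{L^2}\lesssim L$, we get
\[
\iint w\,|u(t,x+y)-u(t,x)|^2\lesssim L^{-3/5}+y^2L^2 .
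\]
The choice $L=\kappa_0|y|^{-10/13}$ completes the proof.
\end{proof}

\begin{lemma}\label{L:limit}
Let $u_n$ satisfy the hypotheses of Proposition~\ref{P:apriori} on $[0,T_n]$, with the same $M$ and $\cK$, and with viscosities $\nu_n\to0$. Suppose that $u_n(0)\to u_0$ in $L^2$ and $T_n\to T_*$. Then there are a subsequence and a function $\tilde u$ on $[0,T_*]$ such that $\tilde u(0)=u_0$ and
\[
u_n(t_n)\rightharpoonup\tilde u(t_*)\ \text{ in }L^2(\R)\qquad\text{whenever }t_n\le T_n\text{ and }t_n\to t_* .
\]
If $T_*>0$, then $\tilde u$ is a weak solution with $\Pi(\tilde u)=0$.
\end{lemma}

\begin{proof}
By \eqref{apriori}, $|u_n|^2u_n$ is bounded in $L^{16/15}_{\loc}$. So $t\mapsto\int\alpha u_n\,dx$ is equicontinuous for each $\alpha\in C_c^\infty(\R)$. Extend $u_n$ by $u_n(T_n)$ for $t>T_n$. The Arzel\`a--Ascoli theorem gives the first assertion.

Let $T_*>0$. The translation estimate in \eqref{apriori} upgrades the convergence to strong convergence in $L^2_{\loc}([0,T_*)\times\R)$. The $L^{16/5}$ bound then gives convergence in $L^3_{\loc}$. So $\tilde u$ solves the equation, and it is bounded in $L^{16/5}([0,T_*]\times[y,y+1])$ uniformly in $y$. Its $L^2$-norm on these rectangles tends to zero as $|y|\to\infty$, and \eqref{inf} follows by interpolation.

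Finally, $R_n=\nu_n\dx u_n\to0$ in $L^2_{t,x}$, and the potentials \eqref{pot} converge locally uniformly. Passing to the limit in \eqref{balance} gives $\Pi(\tilde u)=0$.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

\subsection{Proof of Theorem~\ref{main}}
Let $u_0\in L^2(\R)$, and let $u_n$ be Schwartz solutions with $u_n(0)\to u_0$ in $L^2$. By the continuity of $\Phi$, we have $u_n\to\Phi(\cdot)u_0$ in $C(I;L^2)$. Apply Lemma~\ref{L:limit} with $\nu_n=0$, $T_n=T$ and $\cK=\{\Phi(t)u_0:t\in I\}$. It shows that $\Phi(\cdot)u_0$ is a weak solution with zero entropy production. This proves existence and the implication (iv)$\Rightarrow$(i).

A distribution with a sign is a measure, so (i)$\Rightarrow$(ii). Proposition~\ref{P:rigid} gives (ii)$\Rightarrow$(iii). Proposition~\ref{P:uniq}, applied to $u$ and $\Phi(\cdot)u_0$, gives (iii)$\Rightarrow$(iv). \qed

\subsection{Proof of Theorem~\ref{inviscid}}
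Let $u(t)=\Phi(t)u_0$, $M=\|u_0\|_{L^2}^2$ and $\cK=u(I)$. By approximation with Schwartz solutions, $\|u(t)\|_{L^2}=\|u_0\|_{L^2}$. With $\delta$ from Proposition~\ref{P:apriori}, let $T_\nu$ be the largest $t\le T$ such that $\|u_\nu-u\|_{C([0,t];L^2)}\le\delta/2$. We claim that
\begin{equation}\label{claim}
\|u_\nu-u\|_{C([0,T_\nu];L^2)}\to0\qquad\text{as }\nu\downarrow0 .
\end{equation}
Otherwise there are $\nu_n\to0$ and $t_n\le T_{\nu_n}$ for which $\|u_{\nu_n}(t_n)-u(t_n)\|_{L^2}$ is bounded below. We may assume that $T_{\nu_n}\to T_*$ and $t_n\to t_*$. By Lemma~\ref{L:limit} and Theorem~\ref{main}, a subsequence of $u_{\nu_n}(t_n)$ converges weakly to $u(t_*)$. By \eqref{energy},
\[
\|u_{\nu_n}(t_n)\|_{L^2}\le\|u_0\|_{L^2}=\|u(t_*)\|_{L^2},
\]
so the convergence is strong. This is a contradiction, and \eqref{claim} follows. By continuity in time, \eqref{claim} forces $T_\nu=T$ for small $\nu$. \qed

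\subsection{Proof of Corollary~\ref{UU}}
Let $u\in L^\infty(I;H^{1/6})$ be a distributional solution. Since $H^{1/6}\subset L^3$, we have $F\in L^\infty_tL^1_x$, and $u$ is a weak solution. It suffices to prove that $u\in L^4(I\times\R)$. Indeed, in that case $R_\eps\to0$ in $L^{4/3}$ and $\bar R_\eps u^\eps\to0$ in $L^1$, so \eqref{balance} for $u^\eps$ gives $\Pi(u)=0$ in the limit. The corollary then follows from Theorem~\ref{main} and the continuity of $\Phi$ on $H^s$.

Let $u_N$, $F_N$, $N=1,2,4,\dots$, be inhomogeneous Littlewood--Paley pieces. Constants may depend on $T$ and $\|u\|_{L^\infty H^{1/6}}$. For $0<\tau\le T$,
\begin{equation}\label{RS}
\|u_N\|_{L^2_tL^\infty_x}\lesssim\tau^{-1/4}\|u_N\|_{L^2_tL^2_x}+N\tau^{1/2}\|F_N\|_{L^2_tL^1_x}.
\end{equation}
To see this, split $I$ into intervals of length comparable to $\tau$. On each of them, start the Duhamel formula at a time where $\|u_N\|_{L^2}^2$ is at most its average. Apply the $L^4_tL^\infty_x$ Strichartz estimate to the linear term and the $L^1\to L^\infty$ dispersive estimate to the integral term. Then sum the squares.

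Put $c_N(t)=N^{1/6}\|u_N(t)\|_{L^2}$, so that $\sum c_N^2\lesssim1$, and
\[
y_L(t)=\sum_{N\le L}\|u_N(t)\|_{L^\infty}\|u_N(t)\|_{L^2},\qquad Y_L=\|y_L\|_{L^2(I)}.
\]
The square function estimate and the Cauchy--Schwarz inequality give
\begin{equation}\label{yL}
\|u_{\le L}(t)\|_{L^4}^2\lesssim y_L(t),\qquad Y_L^2\lesssim\sum_{N\le L}N^{-1/3}\|u_N\|_{L^2_tL^\infty_x}^2 .
\end{equation}
First take $\tau=TN^{-14/9}$ in \eqref{RS}. Then $\|u_N\|_{L^2_tL^\infty_x}\lesssim N^{2/9}$, and so $Y_L\lesssim L^{1/18}$.

Next write $F=\sum_K\big(F(u_{\le K})-F(u_{\le K/2})\big)$, with $u_{\le1/2}=0$. The $K$th term has frequencies $O(K)$, and its $L^1$-norm is $O(\|u_K\|_{L^2}\,y_K)$. Hence
\[
N^{1/6}\|F_N\|_{L^1}\lesssim\sum_{K\gtrsim N}(N/K)^{1/6}c_Ky_K .
\]
For $K\le L$ we use $y_K\le y_L$ and Young's inequality on $\ell^2$. For $K>L$ we use $c_K\lesssim1$. This gives
\[
\Big(\sum_{N\le L}N^{1/3}\|F_N\|_{L^1}^2\Big)^{1/2}\lesssim\sum_{K\ge L}(L/K)^{1/6}y_K .
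\]
Now take $\tau=\theta TN^{-4/3}$ in \eqref{RS}, with $0<\theta\le1$. By \eqref{yL},
\[
Y_L\lesssim\theta^{-1/4}+\theta^{1/2}\sum_{K\ge L}(L/K)^{1/6}Y_K .
\]
For $L_0\ge1$, the number $Y^*=\sup_K\min\{1,(L_0/K)^{1/12}\}\,Y_K$ is finite, because $Y_K\lesssim K^{1/18}$. The last inequality gives $Y^*\lesssim\theta^{-1/4}+\theta^{1/2}Y^*$, with a constant independent of $L_0$. Choosing $\theta$ small and letting $L_0\to\infty$, we obtain $\sup_LY_L<\infty$. By \eqref{yL}, $u\in L^4(I\times\R)$. \qed

\end{document}
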